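\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem $(\star)$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\T}{^{\mathsf{T}}}

\title{Linear syzygies and the Pythagoras numbers\\ of ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

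\maketitle

\begin{abstract}
We show that, for all $d\ge 2$, a real ternary form of degree $2d$ that is
a sum of squares is a sum of $d+1$ squares. This is best possible, so it
determines the Pythagoras numbers of ternary forms in every degree. More
generally, we determine the Pythagoras numbers of symmetric matrices of
ternary forms, of any size and any degrees. The proof is an induction over
spaces of forms, in which only the linear syzygies are remembered.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

If a real form is a sum of squares, its \emph{length} is the least number
of squares needed to write it. The \emph{Pythagoras number} $p(n,2d)$ is
the largest length of a sum of squares of degree $2d$ in $n$ variables. It
is elementary that $p(n,2)=n$ and $p(2,2d)=2$, and Hilbert's theorem on
ternary quartics \cite{Hilbert} gives $p(3,4)=3$. The systematic study of
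these numbers was begun by Choi, Lam and Reznick \cite{CLR}.

In three variables, the answer is known to within one:
\begin{equation}\label{eq:known}
        d+1 \;\le\; p(3,2d) \;\le\; d+2 .
\end{equation}
The lower bound is due to Scheiderer \cite{Scheiderer}. The upper bound is
due to Leep, and is recorded in the same paper. It also follows from the
theorem of Blekherman, Plaumann, Sinn and Vinzant \cite{BPSV} on varieties
of minimal degree, because the $d$-th Veronese surface lies on a rational
normal scroll of dimension $d+1$. See \cite{BSSV} for the general context
of both bounds.

Scheiderer also showed that $p(3,6)=4$. Blekherman, Dunbar and Sinn
\cite{BDS} then showed that $p(3,2d)=d+1$ when $2d$ is $8$, $10$ or $12$,
by a case analysis based on Diesel's description of Gorenstein ideals of
height three. As far as we are aware, no value with $2d\ge 14$ has been
determined. This leaves the following.

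\begin{problem}
Decide, for each $d$, which of the two values in \eqref{eq:known} is taken
by $p(3,2d)$.
\end{problem}

\subsection{Statement of the result}

The lower value is the correct one, except for quadratic forms.

\begin{theorem}\label{thm:main}
For all $d\ge 2$, we have $p(3,2d)=d+1$.
\end{theorem}

The same proof treats matrices of forms. Write $A=\R[x,y,z]$, and let $A_d$
be the space of forms of degree $d$. Given integers $d_1,\dots,d_k\ge 0$,
regard the elements of $A_{d_1}\oplus\dots\oplus A_{d_k}$ as column
vectors, and call the symmetric matrix $ff\T$ the \emph{square} of the
vector $f$. Let $P(d_1,\dots,d_k)$ be the largest length of a sum of such
squares. Thus $P(d)=p(3,2d)$.

\begin{theorem}\label{thm:matrix}
We have
\[
        P(d_1,\dots,d_k) = \sum_{i=1}^{k} (d_i+1),
\]
unless one of the $d_i$ is $1$ and all the others are $0$. In that case
$P(d_1,\dots,d_k)=k+2$.
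\end{theorem}

For example, when all the $d_i$ equal $1$, the theorem says that for
$k\ge 2$ the largest length of a biquadratic sum of squares on
$\R^3\times\R^k$ is $2k$.

Our approach has parallels with Kronheimer and Mrowka's calculation of
singular instanton homology in \cite{KM}. They obtain relations by
Mumford's device, that the Chern classes of a bundle vanish above its rank.
They then recover a whole ideal of relations from the top two layers of its
generators, because those layers already determine the matrix of linear
syzygies \cite[sections 4 and 6]{KM}. Both ideas have analogues here, though no result of
that paper is needed.

We keep only two consecutive graded pieces of an ideal or module, together
with the multiplication by linear forms between them. We call this a
\emph{net}. Its \emph{index} is the difference of the two dimensions, which
is $d+1$ for the pair $(A_{d-1},A_d)$. If the index does not bound the
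length, then the cone of short sums of squares has a wall running through
the interior of the cone of all sums of squares. The normal to the wall
determines a smaller net, and a Chern class calculation shows that its
index is strictly smaller. This sets up an induction, whose only exceptional
case is excluded by a second-order test along the wall.

Some of the other ingredients also have precedents. Studying the boundary
of the set of short sums goes back to Hilbert \cite{Hilbert}, and the use
of the Gorenstein ideal defined by a normal to that boundary is the
starting point of \cite{BDS}. Syzygies are used as second-order test
directions by Legat, Yuan and Parrilo \cite{LYP}, and in \cite{BSVZ}. The
lower bound in Theorem~\ref{thm:matrix} adapts Scheiderer's argument. What
is new is the induction over nets, and the treatment of its exceptional
case.

\subsection{Outline}

In section~\ref{sec:nets} we define nets and state the general upper bound,
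Theorem~\ref{thm:net}. Section~\ref{sec:functionals} associates a smaller
net to a linear functional, and contains the Chern class calculation.
Section~\ref{sec:walls} analyzes a hypothetical wall and completes the
induction. In section~\ref{sec:calculation} we write down sums of squares
of maximal length and deduce Theorems~\ref{thm:main} and \ref{thm:matrix}.
A few extensions are noted in section~\ref{sec:further}.

Apart from basic algebraic geometry, we use only Sard's theorem and three
standard facts about semialgebraic sets \cite[Chapter 2]{BCR}: the image of
such a set under a polynomial map is semialgebraic; each such set is a
finite disjoint union of smooth semialgebraic submanifolds; and
$\dim(\overline S\setminus S)<\dim S$ for nonempty $S$.

\section{Sums of squares on a net}\label{sec:nets}

\subsection{Nets}

Let $V$ be a real vector space of dimension $3$, with basis $x,y,z$. A
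subscript $\C$ denotes complexification.

\begin{definition}
A \emph{net} is a pair $(J,I)$ of finite-dimensional real vector spaces
with a bilinear map $V\times J\to I$, written $(\ell,a)\mapsto \ell a$. Its
\emph{index} is
\[
        h = \dim I-\dim J .
\]
We write $Q$ for the quotient of $\Sym^2 I$ by the span of the elements
\begin{equation}\label{eq:minor}
        (\ell a)(\ell' b)-(\ell' a)(\ell b),
        \qquad \ell,\ell'\in V,\quad a,b\in J,
\end{equation}
and for $u,v\in I$ we write $uv$ for their product in $Q$. The net is
\emph{admissible} if
\begin{itemize}
\item[(N1)] $\ell a\ne 0$ whenever $\ell\in V_\C$ and $a\in J_\C$ are
nonzero; and
\item[(N2)] if $f_1,\dots,f_j\in I$ and $\sum f_i^2=0$ in $Q$, then every
$f_i$ is zero.
\end{itemize}
\end{definition}

One should think of $a\in J$ as recording the linear syzygies
$\ell'\cdot(\ell a)=\ell\cdot(\ell' a)$ among the elements of $I$.

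A \emph{subnet} is a pair of subspaces $J_0\subset J$ and $I_0\subset I$
with $VJ_0\subset I_0$. There is then a natural map $Q_0\to Q$, which takes
squares to squares. It follows that a subnet of an admissible net is
admissible.

\begin{example}\label{ex:forms}
Take $V=A_1$ and
\[
        J=\bigoplus_{i=1}^k A_{d_i-1},\qquad I=\bigoplus_{i=1}^k A_{d_i},
\]
where $A_{-1}=0$. The index is $\sum(d_i+1)$, and (N1) holds because
$A_\C$ is a domain. The linear map from $\Sym^2 I$ to symmetric matrices of
forms given by $f^2\mapsto ff\T$ kills the elements \eqref{eq:minor}, so it
is defined on $Q$. If $\sum f_if_i\T=0$, the diagonal entries show that
every $f_i$ is zero. So (N2) holds too.
\end{example}

The upper bounds in the introduction are special cases of the following
statement, whose proof occupies us until the end of
section~\ref{sec:walls}.

\begin{theorem}\label{thm:net}
Let $(J,I)$ be an admissible net of index $h$, with $\dim J\ne 1$. Then
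every sum of squares in $Q$ is a sum of $h$ squares.
\end{theorem}

From now on $(J,I)$ is admissible. Define
\[
        \sigma_j : I^{j}\to Q,\qquad
        \sigma_j(f_1,\dots,f_j)=f_1^2+\dots+f_j^2 .
\]
Let $\Sigma_j$ be the image of $\sigma_j$, and let $\Sigma$ be the union of
the $\Sigma_j$. We record some elementary facts.

\begin{lemma}\label{lem:cones}
\begin{enumerate}
\item Each $\Sigma_j$ is closed and semialgebraic.
\item If $f_1,\dots,f_j$ span a space of dimension $e$, then
$\sum f_i^2\in\Sigma_e$.
\item The cone $\Sigma$ is convex and semialgebraic, and its interior is
nonempty.
\item Suppose $f_1,\dots,f_j$ is a basis of $W\subset I$, and give $W$ the
inner product for which this basis is orthonormal. Then all orthonormal
bases of $W$ have the same sum of squares.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\sigma_j$ is homogeneous, and by (N2) it vanishes only at the
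origin. So it is proper, which gives (1). Statements (2) and (4) hold
already in $\Sym^2 I$, by linear algebra. By (2), we have
$\Sigma=\Sigma_{\dim I}$. This is a convex cone that spans $Q$, which gives
(3).
\end{proof}

\subsection{Base points}

Let $X\subset I_\C^*$ be the cone of linear functionals $\phi$ for which
the bilinear form $(\ell,a)\mapsto\phi(\ell a)$ on $V_\C\times J_\C$ has
rank at most $1$. These are exactly the $\phi$ for which the rule
$uv\mapsto\phi(u)\phi(v)$ kills the elements \eqref{eq:minor}. So each
$\phi\in X$ defines a functional $\phi^2$ on $Q_\C$.

\begin{definition}
A \emph{base point} of a subspace $W\subset I$ is a nonzero $\phi\in X$
that vanishes on $W$.
\end{definition}

The next lemma belongs to the theory of Steiner bundles (compare
\cite{Arrondo}). We include a proof.

\begin{lemma}\label{lem:dimX}
If $\dim J\ge 2$, then the cone $X$ has dimension at most $h$.
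\end{lemma}

\begin{proof}
We work over $\C$ and drop the subscripts. Put $m=\dim J$. By (N1), the
annihilator $(\ell J)^\perp\subset I^*$ has dimension $h$ for every
$\ell\neq 0$. Let $S$ be the union of these annihilators as $\ell$ runs
through the nonzero elements of $\Span(x,z)$. This is the image of a rank-$h$
vector bundle on $\PP^1$ under a proper map. So $S$ is closed and
irreducible, and $\dim S\le h+1$. It contains $X$, because for $\phi\in X$
the functionals $\phi(x\,\cdot)$ and $\phi(z\,\cdot)$ on $J$ are linearly
dependent. It is therefore enough to show that $(zJ)^\perp$ is not
contained in $X$.

Suppose that it is. As $\phi$ runs through $(zJ)^\perp$, the $2\times m$
matrices with rows $\phi(x\,\cdot)$ and $\phi(y\,\cdot)$ form a linear space
of matrices of rank at most $1$. In such a space, either all columns of all
the matrices lie on one line, or all rows do.

In the first case there is a nonzero $\ell\in\Span(x,y)$ with
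$\ell J\subset zJ$. The endomorphism $z^{-1}\ell$ of $J$ has an
eigenvector $a$. Then $(\ell-cz)a=0$ for some $c$, contrary to (N1).

In the second case there is a hyperplane $J_1\subset J$ with
$VJ_1\subset zJ$. So the map $V\otimes J_1\to I$ has rank at most $m$. But
$J_1\ne 0$, and by (N1) the projectivized kernel of this map is disjoint
from the Segre variety $\PP(V)\times\PP(J_1)$, whose dimension is $m$. The
rank is therefore at least $m+1$, a contradiction.
\end{proof}

\section{The kernel of a functional}\label{sec:functionals}

\subsection{A subnet and its quotient}

Let $\lambda$ be a nonzero real linear functional on $Q$. It defines a
nonzero symmetric bilinear form $\beta(u,v)=\lambda(uv)$ on $I$, and the
relations \eqref{eq:minor} say that
\begin{equation}\label{eq:hankel}
        \beta(\ell a,\ell' b)=\beta(\ell' a,\ell b).
\end{equation}
Define a subnet and its quotient by
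\begin{equation}\label{eq:kernel}
\begin{aligned}
        I_0&=\ker\beta, &\qquad J_0&=\{\,a\in J \mid Va\subset I_0\,\},\\
        \hat I&=I/I_0, &\qquad \hat J&=J/J_0 .
\end{aligned}
\end{equation}
The form $\beta$ is nondegenerate on $\hat I$, and $\hat I\ne0$. The
multiplication descends to a map $V\times\hat J\to\hat I$, and the induced
map $\hat J\to\operatorname{Hom}(V,\hat I)$ is injective by the definition
of $J_0$. We extend $\beta$ to be complex bilinear.

\begin{definition}
The functional $\lambda$ is \emph{free} if $I_0$ has no base point.
\end{definition}

\begin{lemma}\label{lem:planes}
Suppose $\lambda$ is free, and let $\Pi\subset V_\C$ be a $2$-dimensional
subspace. Then:
\begin{enumerate}
\item the products $\ell a$ with $\ell\in\Pi$ and $a\in\hat J_\C$ span
$\hat I_\C$;
\item if $a\in\hat J_\C$ and $\Pi a=0$, then $a=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, there is a nonzero $\phi\in I_\C^*$ that vanishes on $I_0$
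and on $\Pi J_\C$. The form $\phi(\ell a)$ then factors through the line
$V_\C/\Pi$, so $\phi$ is a base point of $I_0$.

For (2), take $\ell\in V_\C$, $\ell'\in\Pi$ and $b\in\hat J_\C$. By
\eqref{eq:hankel},
\[
        \beta(\ell a,\ell' b)=\beta(\ell' a,\ell b)=0 .
\]
By (1) and the nondegeneracy of $\beta$, we have $\ell a=0$. This holds for
all $\ell$, so $a=0$.
\end{proof}

\subsection{A Chern class above the rank}

\begin{proposition}\label{prop:drop}
If $\lambda$ is free, then $\dim\hat I>\dim\hat J$. Equivalently, the index
of the subnet $(J_0,I_0)$ is strictly less than $h$.
\end{proposition}

\begin{proof}
Put $r=\dim\hat I$ and $s=\dim\hat J$. The planes $\Pi\subset V_\C$ are
parametrized by a projective plane, which carries a tautological bundle
$\cT$ of rank $2$. If $t$ is the hyperplane class, then
\[
        c(\cT)=(1+t)^{-1}=1-t+t^2,\qquad c(\Lambda^2\cT)=1-t .
\]
Consider the maps of vector bundles
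\begin{equation}\label{eq:monad}
        \Lambda^2\cT\otimes\hat J_\C
        \xrightarrow{\ \iota\ } \cT\otimes\hat I_\C
        \xrightarrow{\ \pi\ } \cO\otimes\hat J_\C^*
\end{equation}
given by
\[
        \iota\bigl((\ell\wedge\ell')\otimes a\bigr)
              =\ell\otimes\ell' a-\ell'\otimes\ell a,
        \qquad
        \pi(\ell\otimes v)(b)=\beta(v,\ell b).
\]
We have $\pi\iota=0$ by \eqref{eq:hankel}. By Lemma~\ref{lem:planes}(2),
the map $\iota$ is injective on every fiber. By the same lemma and the
nondegeneracy of $\beta$, so is the transpose of $\pi$.

It follows that $\ker\pi/\operatorname{im}\iota$ is a vector bundle of rank
$2(r-s)$, and in particular $r\ge s$. Its total Chern class is
\[
        (1-t+t^2)^{r}(1-t)^{-s}.
\]
If $r=s$, this class is $1+rt^2$, while the bundle has rank zero. That is
impossible, because $r>0$. So $r>s$, and the index of $(J_0,I_0)$ is
$h-(r-s)<h$.
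\end{proof}

\begin{remark}
The complex \eqref{eq:monad} is a monad of the kind used to describe stable
bundles with odd first Chern class on the plane \cite{Hulek}.

The excluded case $r=s$ does occur when there are base points. For the net
$(A_{d-1},A_d)$, let $\lambda$ be the sum of the evaluations at $d(d+1)/2$
real points lying on no curve of degree $d-1$. Then $r=s=d(d+1)/2$, and
$I_0$ is spanned by the maximal minors of a $d\times(d+1)$ matrix of linear
syzygies. These are ideals of the kind parametrized in
\cite[section 6]{KM}, and they will supply our lower bound.
\end{remark}

\subsection{Short sums fill an open set}

For a subspace $W\subset I$, write $W\cdot I\subset Q$ for the span of the
products $wu$ with $w\in W$ and $u\in I$. If $W$ is the span of
$f_1,\dots,f_h$, then $W\cdot I$ is the image of the derivative of
$\sigma_h$ at $(f_1,\dots,f_h)$.

\begin{proposition}\label{prop:interior}
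If $\dim J\ge 2$, then $\Sigma_h$ has nonempty interior in $Q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dimX}, the $h$-dimensional subspaces of $I_\C$ without
base points form a nonempty Zariski open set in the Grassmannian. So do the
complements of $zJ_\C$. The real points of the Grassmannian are Zariski
dense, so there is a real subspace $W$ without base points such that
$I=W\oplus zJ$.

Suppose $W\cdot I\neq Q$, and choose $\lambda\ne0$ vanishing on $W\cdot I$.
Then $W\subset I_0$, so $\lambda$ is free and $\hat I=z\hat J$. This
contradicts Proposition~\ref{prop:drop}. Hence $W\cdot I=Q$, and $\sigma_h$
is a submersion at any basis of $W$.
\end{proof}

\section{Walls}\label{sec:walls}

\subsection{Conditions of first and second order}

We now examine what a failure of Theorem~\ref{thm:net} would entail.

\begin{proposition}\label{prop:wall}
Suppose that $\dim J\ge2$ and $\Sigma_h\ne\Sigma$. Then there are an element
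$f\in\Sigma_h$ lying in the interior of $\Sigma$, and a nonzero
$\lambda\in Q^*$, with the following property. For every representation
$f=f_1^2+\dots+f_h^2$, with $W=\Span(f_1,\dots,f_h)$, we have:
\begin{itemize}
\item[\textup{(W1)}] $W\cdot I=\ker\lambda$;
\item[\textup{(W2)}] if $u_1,\dots,u_h\in I$ satisfy $\sum f_iu_i=0$ in
$Q$, then $\sum\lambda(u_i^2)\ge 0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $q=\dim Q$, and let $\Omega$ be the interior of $\Sigma$. By
Lemma~\ref{lem:cones}, the set $\Omega$ is convex and dense in $\Sigma$,
and $\Sigma_h$ is closed. So $U=\Omega\setminus\Sigma_h$ is a nonempty open
semialgebraic set. Put
\[
        Z=\Omega\cap(\overline U\setminus U).
\]
Then $Z\subset\Sigma_h$ and $\dim Z\le q-1$.

The set $\Omega\setminus Z$ is the disjoint union of the open sets $U$ and
$\Omega\setminus\overline U$. The second of these contains the interior of
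$\Sigma_h$, which is nonempty by Proposition~\ref{prop:interior}. Thus $Z$
disconnects $\Omega$. A semialgebraic set of dimension at most $q-2$ cannot
do this: any two points of its complement could be joined to a general
third point of $\Omega$ by segments that miss it. So $\dim Z=q-1$.

We can therefore choose a smooth coordinate ball $B\subset\Omega$ in which
$Z$ is the zero set of one of the coordinates, say $\psi$. Each of the two
halves of $B\setminus Z$ is connected, so it is either contained in $U$ or
disjoint from $U$. At least one is contained in $U$, because
$Z\subset\overline U$. After changing the sign of $\psi$ if necessary, we
have
\begin{equation}\label{eq:side}
        \psi\ge 0 \quad\text{on }\ \Sigma_h\cap B .
\end{equation}

Write the semialgebraic set $\sigma_h^{-1}(Z)$ as a finite union of smooth
submanifolds, and intersect each with $\sigma_h^{-1}(B)$. By Sard's
theorem, there is a point $f\in Z\cap B$ which is a regular value of all
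the resulting maps to the manifold $Z\cap B$. Let $\lambda$ be the
derivative of $\psi$ at $f$.

Take any $\mathbf f=(f_1,\dots,f_h)$ with $\sigma_h(\mathbf f)=f$. By the
choice of $f$, the image of the derivative of $\sigma_h$ at $\mathbf f$
contains $T_fZ=\ker\lambda$. By \eqref{eq:side}, the function
$\psi\circ\sigma_h$ has a local minimum at $\mathbf f$, so that image is
also contained in $\ker\lambda$. This proves (W1).

If $\sum f_iu_i=0$, then
\[
        \sigma_h(\mathbf f+\epsilon\mathbf u)=f+\epsilon^2\sum u_i^2 .
\]
Applying \eqref{eq:side} and letting $\epsilon$ tend to $0$ gives (W2).
\end{proof}

\begin{lemma}\label{lem:wall}
Let $f$ and $\lambda$ be as in Proposition~\ref{prop:wall}, and use the
notation \eqref{eq:kernel}. Then:
\begin{enumerate}
\item $W\subset I_0$ for every representation of $f$ by $h$ squares;
\item the form $\beta$ takes both positive and negative values on the
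diagonal;
\item $f\notin\Sigma_{h-1}$;
\item $\lambda$ is free.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from (W1), and it gives $\lambda(f)=0$. A nonzero
functional that vanishes at an interior point of $\Sigma$ takes both signs
on $\Sigma$, and hence on squares. This is (2).

If $f\in\Sigma_{h-1}$, there is a representation with $f_h=0$. Then (W2)
applies to $(0,\dots,0,u)$ for every $u\in I$, and gives $\beta(u,u)\ge0$.
This contradicts (2), and so proves (3).

Finally, suppose $\phi$ is a base point of $I_0$. Then $\phi^2$ is a
nonzero functional on $Q_\C$ that vanishes on $W\cdot I$. By (W1), it is a
multiple of $\lambda$. So the real form $\beta$ has rank $1$, and is
semidefinite. This again contradicts (2).
\end{proof}

\subsection{A conic of hyperplanes}

Theorem~\ref{thm:net} excludes nets with $\dim J=1$, and the conclusion is
false for them. So the induction will give no information when
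$\dim J_0=1$. For octics, such a subnet arises when $\lambda$ is the socle
functional of a complete intersection $(g,k_1,k_2)$ of degrees $3$, $4$,
$4$. There $J_0$ is spanned by $g$, and $I_0$ by the five quartics
$xg,yg,zg,k_1,k_2$. We now show that no wall is of this kind.

\begin{proposition}\label{prop:conic}
If $f$ and $\lambda$ are as in Proposition~\ref{prop:wall}, then
$\dim J_0\ne 1$.
\end{proposition}

\begin{proof}
Suppose that $J_0$ is spanned by $g\ne 0$, and choose a representation
$f=f_1^2+\dots+f_h^2$. The $f_i$ are linearly independent, by
Lemma~\ref{lem:wall}(3) and Lemma~\ref{lem:cones}(2), and they lie in
$I_0$. So $\dim I_0\ge h$. On the other hand $\lambda$ is free, and
Proposition~\ref{prop:drop} gives $\dim I_0-1\le h-1$. We conclude that
\begin{equation}\label{eq:tight}
        W=I_0,\qquad \dim\hat I=\dim\hat J+1 .
\end{equation}

Give $W$ the inner product for which the $f_i$ are orthonormal. By (N1),
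the map $\ell\mapsto\ell g$ embeds $V$ in $W$, so $V$ acquires an inner
product also. Let $x_1,x_2,x_3$ be any orthonormal basis of $V$. By
Lemma~\ref{lem:cones}(4), there is a representation of $f$ by $h$ squares
in which $f_i=x_ig$ for $i=1,2,3$.

For $\mathbf a=(a_1,a_2,a_3)\in J^3$, define
\[
        u_1=x_2a_3-x_3a_2,\qquad
        u_2=x_3a_1-x_1a_3,\qquad
        u_3=x_1a_2-x_2a_1,
\]
and put $u_i=0$ for $i>3$. Then $\sum f_iu_i$ is a sum of three elements of
the form \eqref{eq:minor}, so it is zero in $Q$. By (W2), the symmetric
bilinear form
\[
        H(\mathbf a,\mathbf a')
           =\sum_{i=1}^3\beta\bigl(u_i(\mathbf a),u_i(\mathbf a')\bigr)
\]
is positive semidefinite. It descends to $\hat J^3$, and we extend it to be
complex bilinear. Thus $H(\mathbf a,\bar{\mathbf a})\ge0$ for all
$\mathbf a\in\hat J_\C^3$. If equality holds, then the real and imaginary
parts of $\mathbf a$ lie in the kernel of $H$, and so does $\mathbf a$.

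Put $\zeta=x_1+ix_2$. For $a\in\hat J_\C$ and $\mathbf a=(0,0,a)$, the
identity \eqref{eq:hankel} gives
\begin{equation}\label{eq:positive}
        \beta\bigl(\zeta a,\overline{\zeta a}\bigr)
          =\beta(x_1a,x_1\bar a)+\beta(x_2a,x_2\bar a)
          =H(\mathbf a,\bar{\mathbf a})\ge 0 .
\end{equation}

We claim that multiplication by $\zeta$ is injective on $\hat J_\C$.
Suppose $\zeta a=0$. By \eqref{eq:positive}, the vector $(0,0,a)$ lies in
the kernel of $H$. Pairing it with $(b,0,0)$ and with $(0,b,0)$, we find
\[
        \beta(x_1a,x_3b)=\beta(x_2a,x_3b)=0
        \qquad\text{for all } b\in\hat J_\C .
\]
We also have $\beta(\ell a,\zeta b)=\beta(\zeta a,\ell b)=0$ for all $\ell$
and $b$. So $x_1a$ and $x_2a$ are both $\beta$-orthogonal to
$\Pi\hat J_\C$, where $\Pi=\Span(\zeta,x_3)$. By Lemma~\ref{lem:planes}(1)
they are both zero. By Lemma~\ref{lem:planes}(2), applied to the plane
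$\Span(x_1,x_2)$, we have $a=0$. This proves the claim.

Let $C\subset\PP(V_\C)$ be the smooth conic of null directions for the
inner product. Every point of $C$ is represented by $x_1+ix_2$ for some
orthonormal basis of $V$. By the claim and \eqref{eq:tight}, the subspace
$\zeta\hat J_\C$ is a hyperplane in $\hat I_\C$ for every $[\zeta]\in C$.
We therefore have a holomorphic map
\[
        \gamma: C\to\PP(\hat I_\C^*),\qquad
        \gamma([\zeta])=\zeta\hat J_\C .
\]

By Lemma~\ref{lem:wall}(2), there is a real vector $e\in\hat I$ with
$\beta(e,e)<0$. By \eqref{eq:positive}, none of the hyperplanes
$\zeta\hat J_\C$ contains $e$. The hyperplanes not containing $e$ form an
affine space, and $C$ is compact and connected. So $\gamma$ is constant.

Now let $\Pi$ be the plane spanned by two distinct points of $C$. The
products in $\Pi\hat J_\C$ all lie in one hyperplane of $\hat I_\C$, which
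contradicts Lemma~\ref{lem:planes}(1).
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
We use induction on $\dim I$. If $J=0$, then $h=\dim I$, and the result is
Lemma~\ref{lem:cones}(2). This includes the case $I=0$, by (N1).

Suppose then that $\dim J\ge2$ and $\Sigma_h\ne\Sigma$. Take $f$ and
$\lambda$ from Proposition~\ref{prop:wall}, and consider the subnet
$(J_0,I_0)$. It is admissible, and $\dim I_0<\dim I$ because $\beta\ne0$.
We have $\dim J_0\ne1$ by Proposition~\ref{prop:conic}. So the theorem
holds for $(J_0,I_0)$. The index $h_0$ of this subnet is at most $h-1$, by
Lemma~\ref{lem:wall}(4) and Proposition~\ref{prop:drop}.

By Lemma~\ref{lem:wall}(1), the element $f$ is the image of a sum of
squares under the natural map $Q_0\to Q$. Hence
$f\in\Sigma_{h_0}\subset\Sigma_{h-1}$. This contradicts
Lemma~\ref{lem:wall}(3).
\end{proof}

\section{Calculation of the Pythagoras numbers}\label{sec:calculation}

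\subsection{Products of linear forms}

To show that the upper bound is attained, we follow Scheiderer
\cite{Scheiderer} in using forms with many real zeros. The verification is
shortest when the zeros are the vertices of a line arrangement, so that the
forms vanishing there are spanned by products of linear forms.

Fix $d_1,\dots,d_k$ and put $h=\sum(d_i+1)$. Choose $h$ real linear forms
\[
        \ell_{ia},\qquad 1\le i\le k,\quad 0\le a\le d_i,
\]
such that every set of at most three of them is linearly independent. Put
$L_i=\prod_a\ell_{ia}$. Let $g_{ia}$ be the column vector whose $i$-th
entry is $L_i/\ell_{ia}$ and whose other entries are zero.

\begin{proposition}\label{prop:lower}
The matrix $F=\sum_{i,a}g_{ia}g_{ia}\T$ has length exactly $h$.
\end{proposition}

\begin{proof}
Suppose $F=\sum_{\nu=1}^{N}f_\nu f_\nu\T$. The $i$-th diagonal entry of $F$
vanishes at each of the real points $\ell_{ia}=\ell_{ib}=0$, for $a\ne b$.
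So the $i$-th entry $w$ of each $f_\nu$ vanishes at these points too.

On the line $\ell_{ia}=0$, the form $w$ has degree $d_i$ and vanishes at the
$d_i$ distinct zeros of $L_i/\ell_{ia}$. So it agrees on this line with
$c_aL_i/\ell_{ia}$, for some $c_a\in\R$. The difference
$w-\sum_ac_aL_i/\ell_{ia}$ has degree $d_i$ and vanishes on $d_i+1$ lines,
so it is zero. Each $f_\nu$ is therefore a linear combination of the
$g_{ia}$. Let $\mathbf c_\nu\in\R^h$ be its vector of coefficients, and put
\[
        G=\sum_{\nu=1}^N\mathbf c_\nu\mathbf c_\nu\T-\mathbf 1_h .
\]
Dividing the $(i,j)$ entry of the equation $\sum f_\nu f_\nu\T=F$ by
$L_iL_j$, we obtain
\begin{equation}\label{eq:gram}
        \sum_{a,b}\frac{G_{ia,jb}}{\ell_{ia}\ell_{jb}}=0 .
\end{equation}

The rational functions $1/(\ell\ell')$, indexed by unordered pairs of the
chosen forms with repetition allowed, are linearly independent. Indeed,
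given a linear relation, multiplying by $\ell^2$ and restricting to the line
$\ell=0$ shows that the coefficient of $1/\ell^2$ vanishes. For
$\ell\ne\ell'$, multiplying what remains by $\ell\ell'$ and evaluating at
the point $\ell=\ell'=0$ shows that the coefficient of $1/(\ell\ell')$
vanishes.

Since $G$ is symmetric, \eqref{eq:gram} now gives $G=0$. So
$\sum\mathbf c_\nu\mathbf c_\nu\T$ has rank $h$, and $N\ge h$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Consider the admissible net of Example~\ref{ex:forms}. Its index is
$h=\sum(d_i+1)$, and
\[
        \dim J=\sum_{i=1}^k \frac{d_i(d_i+1)}{2}.
\]
This equals $1$ only in the exceptional case of the theorem. In every other
case, Theorem~\ref{thm:net} shows that a sum of squares in $Q$ is a sum of
$h$ squares. Applying the map $f^2\mapsto ff\T$ gives
$P(d_1,\dots,d_k)\le h$, and Proposition~\ref{prop:lower} gives the reverse
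inequality.

In the exceptional case, $\dim I=k+2$, and the map from $\Sym^2I$ to
matrices of forms is injective. So the length of a sum of squares is its
rank as a symmetric tensor, and the largest length is $k+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
This is the case $k=1$ of Theorem~\ref{thm:matrix}, with $d_1=d\ge2$.
\end{proof}

\section{Further remarks}\label{sec:further}

\subsection{Subspaces and more variables}

Theorem~\ref{thm:net} does not require $I$ to be a complete space of forms,
nor does it restrict the number of variables. The verification in
Example~\ref{ex:forms} applies without change in the following setting.

\begin{corollary}\label{cor:subspace}
Let $V$, $J$ and $I$ be finite-dimensional spaces of real polynomials in any
number of variables, with $\dim V=3$, $\dim J\ne1$ and $VJ\subset I$. Then
every sum of squares of elements of $I$ is a sum of $\dim I-\dim J$ squares
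of elements of $I$. \qed
\end{corollary}

Let $V$ be spanned by three of the $n$ variables, and let $J$ and $I$
consist of all forms of degrees $d-1$ and $d$. We obtain
\[
        p(n,2d)\le\binom{n+d-2}{n-2}\qquad (n\ge3,\ d\ge2).
\]
This improves Leep's general bound by one. It is not sharp in general: it
gives $p(4,4)\le6$, whereas $p(4,4)=5$ by \cite{Scheiderer}. Our argument
uses only three of the variables, and it leaves the general determination
of $p(n,2d)$ for $n\ge4$ open.

\subsection{Other real closed fields}

For fixed degrees $d_1,\dots,d_k$, every sum of squares is a sum of
$\dim I$ squares, over any real closed field. So Theorem~\ref{thm:matrix}
for those degrees is a first-order statement about ordered fields. By the
Tarski--Seidenberg principle, it holds over every real closed field. In
particular, a sum of squares of degree $2d\ge4$ in three variables with
real algebraic coefficients is a sum of $d+1$ squares of forms with real
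algebraic coefficients.

\begin{thebibliography}{99}

\bibitem{Arrondo}
E.~Arrondo.
Schwarzenberger bundles of arbitrary rank on the projective space.
\emph{J. Lond. Math. Soc.} (2) 82, 2010.

\bibitem{BDS}
G.~Blekherman, A.~Dunbar, and R.~Sinn.
Pythagoras numbers for ternary forms.
arXiv preprint, 2024.

\bibitem{BPSV}
G.~Blekherman, D.~Plaumann, R.~Sinn, and C.~Vinzant.
Low-rank sum-of-squares representations on varieties of minimal degree.
\emph{Int. Math. Res. Not.}, 2019.

\bibitem{BSSV}
G.~Blekherman, R.~Sinn, G.~G. Smith, and M.~Velasco.
Sums of squares and quadratic persistence on real projective varieties.
\emph{J. Eur. Math. Soc.} 24, 2022.

\bibitem{BSVZ}
G.~Blekherman, R.~Sinn, M.~Velasco, and S.~Zhang.
Spurious local minima in nonconvex sum-of-squares optimization.
arXiv preprint, 2024.

\bibitem{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\emph{Real Algebraic Geometry}.
Springer, 1998.

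\bibitem{CLR}
M.~D. Choi, T.~Y. Lam, and B.~Reznick.
Sums of squares of real polynomials.
\emph{Proc. Sympos. Pure Math.} 58, Part 2, 103--126, 1995.

\bibitem{Hilbert}
D.~Hilbert.
\"Uber die Darstellung definiter Formen als Summe von Formenquadraten.
\emph{Math. Ann.} 32, 342--350, 1888.

\bibitem{Hulek}
K.~Hulek.
Stable rank-2 vector bundles on $\PP_2$ with $c_1$ odd.
\emph{Math. Ann.} 242, 241--266, 1979.

\bibitem{KM}
P.~B. Kronheimer and T.~S. Mrowka.
Relations in singular instanton homology.
arXiv:2210.07059, 2022.

\bibitem{LYP}
B.~Legat, C.~Yuan, and P.~A. Parrilo.
Low-rank univariate sum of squares has no spurious local minima.
\emph{SIAM J. Optim.} 33, 2023.

\bibitem{Scheiderer}
C.~Scheiderer.
Sum of squares length of real forms.
\emph{Math. Z.} 286, 559--570, 2017.

\end{thebibliography}

\end{document}
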